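\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}\newcommand{\fD}{\mathfrak D}
\newcommand{\bR}{\mathbf R}\newcommand{\bD}{\mathbf D}\newcommand{\bK}{\mathbf K}
\newcommand{\eps}{\varepsilon}

\title{$\Phi^4_3$ measures for Riemannian metrics with half a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bailleul, Dang, Ferdinand and T\^o constructed the $\Phi^4_3$ dynamics and measure on closed $3$-manifolds with a smooth metric, using two renormalization constants that do not depend on the metric. We determine how much regularity this requires. The same constants work for every uniformly elliptic metric whose $H^{1/2}$ energy in balls of radius $R$ is $O(R^{1+\delta})$ for some $\delta>0$. Such a metric may be discontinuous. The result is false for $\delta=0$, and within an explicit family of metrics on the torus it holds if and only if the metric is in $H^{1/2}$. In particular it holds for all $C^\alpha$ metrics if and only if $\alpha>1/2$. It holds for all $W^{1,p}$ metrics if $p>3/2$, and not if $p<3/2$.
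\end{abstract}
\maketitle

\section{Introduction}

The Gaussian free field on a closed Riemannian $3$-manifold $(M,g)$ is the centered field with covariance $P^{-1}$, where $P=1-\Delta_g$. The $\Phi^4_3$ measure is formally its perturbation by the weight $\exp(-\frac14\int u^4)$. The field is not a function, so a divergent mass has to be subtracted. The divergence is created at short distances, where a smooth metric looks flat, and one expects the flat subtraction to work on every smooth manifold. However the leading divergence is linear in the cut-off. It can therefore amplify a deviation from flatness that vanishes at small scales, if it vanishes too slowly.

In flat space the measure goes back to Glimm \& Jaffe \cite{GJ}. Its Langevin dynamics was solved locally by Hairer \cite{Ha} and globally by Mourrat \& Weber \cite{MW}. The works closest to ours form two groups.
\begin{itemize}
\item[--] \emph{Regular geometry, explicit counterterms.} Bailleul, Dang, Ferdinand \& T\^o \cite{BDFT,BDFT2} constructed the dynamics and a non-Gaussian invariant measure for smooth $g$, with universal constants. Bailleul \cite{Ba} proved that this measure is unique. Hairer \& Singh \cite{HS} developed a local theory on smooth manifolds. Singh \cite{Si} and Broux, Singh \& Steele \cite{BSS} renormalize equations with variable coefficients by local functions of the coefficients. It is noted in \cite{Si} that smoothness can be relaxed, with no claim of optimality.
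\item[--] \emph{Oscillating or rough geometry, counterterms adapted to it.} This is the setting of Chen \& Xu \cite{CX} for periodic homogenization, and of Chen \& Yang \cite{CY} for metric measure spaces in the Da Prato--Debussche regime, which does not contain $\Phi^4_3$.
\end{itemize}
We find the threshold at which the universal constants stop working.

\subsection{Universal renormalization for rough metrics}
A \emph{rough metric} on a smooth closed $3$-manifold $M$ is a measurable Riemannian metric bounded above and below by smooth ones. Let $\xi$ be spacetime white noise for the volume of $g$. For $r\in(0,1/8)$ set $\xi_r=e^{-rP}\xi$ and consider the equation of \cite{BDFT},
\begin{equation}\label{spde}
(\partial_t+P)u_r=\sqrt2\,\xi_r-u_r^3+3(a_r-b_r)u_r,\qquad
a_r=\frac{r^{-1/2}}{4\sqrt2\,\pi^{3/2}},\quad b_r=\frac{|\log r|}{16\pi^2}.
\end{equation}
Our hypothesis is that, in the charts of a finite smooth atlas,
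\begin{equation}\label{H}
\int_B\int_B\frac{|g(x)-g(y)|^2}{|x-y|^4}\,dx\,dy\le CR^{1+\delta}\quad\text{for all balls $B$ of radius }R\le1.\tag{H$_\delta$}
\end{equation}
The space $\cC^{-1/2-\eps}$ is defined below from the heat semigroup. For smooth $g$ it is the space used in \cite{BDFT}.

\begin{thm}\label{T1}
Let $g$ be a rough metric satisfying \eqref{H} for some $\delta>0$, and let $\eps>0$ be small enough. For every initial condition $\phi\in\cC^{-1/2-\eps}$ and every $T<\infty$, the solution $u_r$ of \eqref{spde} converges in probability in $C([0,T],\cC^{-1/2-\eps})$ as $r\to0$.
\end{thm}

\begin{thm}\label{T2}
Under the same hypothesis the limit is a Feller Markov process. It has a unique invariant probability measure, and this measure is not Gaussian.
\end{thm}

Equation \eqref{spde} is intrinsic, so by uniqueness the measure is covariant under isometries. Thus Theorems 1.1--1.3 of \cite{BDFT} hold under \eqref{H}. Call $g$ \emph{universal} if the conclusion of Theorem \ref{T1} holds for it. For a bounded measurable function $f$ on $\T^3$ set
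\[
g_f=dx_1^2+e^{2f}dx_2^2+e^{-2f}dx_3^2 .
\]

\begin{thm}\label{T3}
\textup{(a)} If $f$ depends only on $x_1$, then $g_f$ is universal if and only if $f\in H^{1/2}(\T)$.

\textup{(b)} There is a non-universal metric $g_f$ that satisfies \eqref{H} with $\delta=0$. It belongs to the Bessel potential space $H^{s,p}$ whenever $0<s\le1$, $p>1$ and $sp<3/2$.

In the negative cases, the solutions started from $\phi=1$ are not tight in $C([0,T],\cC^{-1/2-\eps})$, for any $T>0$ and any small $\eps$.
\end{thm}

\begin{cor}\label{C4}
\textup{(a)} Let $\omega$ be a concave modulus of continuity. All metrics with modulus $O(\omega)$ are universal if and only if $\int_0^1\omega(\ell)^2\ell^{-2}d\ell<\infty$. In particular all $C^\alpha$ metrics are universal if and only if $\alpha>1/2$.

\textup{(b)} Let $0<s\le1$ and $1<p<\infty$. All rough metrics in $H^{s,p}$ are universal if $s\ge1/2$ and $sp>3/2$. This fails if $s<1/2$ or $sp<3/2$.
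\end{cor}

Some comments are in order.
\begin{itemize}
\item[--] The case $s=1$ covers the Geroch--Traschen class $W^{1,2}$ \cite{GT}, and metrics with cone singularities along a link. By Theorem \ref{T3}(a), a jump across a surface can destroy universality. Compare the boundary divergences found by Gerencs\'er \& Hairer \cite{GH}.
\item[--] The difference between the universal and the intrinsic counterterms acts as a Schr\"odinger potential. Its part linear in the oscillation of $g$ has cancellations. Its quadratic part is controlled by the $H^{1/2}$ energy, and \eqref{H} makes it subcritical. In Theorem \ref{T3} the potential creates bound states of diverging energy.
\item[--] We do not decide the borderline $sp=3/2$, $s\ge1/2$, of Corollary \ref{C4}(b). Also, \eqref{H} cannot be necessary for each individual metric, because universality is preserved by bi-Lipschitz changes of coordinates.
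\end{itemize}

\subsection{Organization of the paper}
Section \ref{S2} proves Theorem \ref{T1} from three estimates, and Section \ref{S3} proves Theorem \ref{T2}. The three estimates are established in Sections \ref{S4}--\ref{S6}. Section \ref{S7} contains the negative results. We use no result of \cite{BDFT}, whose microlocal tools need a smooth metric.

\medskip\noindent\textbf{Notations.} We write $d$ for the distance of a smooth reference metric. Integrals on $M$ are taken for the volume of $g$. For $z=(t,x)$ put $|z-z'|=|t-t'|^{1/2}+d(x,x')$. The kernels
\[
q_t(x,y)=t^{-3/2}\big(1+d(x,y)/\sqrt t\big)^{-10}
\]
satisfy $\int q_t(x,y)dy\lesssim1$ and, under composition, $q_s*q_t\lesssim q_{s+t}$ for bounded times.

Let $p_t$ be the kernel of $e^{-tP}$. We use the De Giorgi--Nash--Aronson estimates, see \cite{SC}, which hold on $M$ and on $\R^3$: for bounded times $p_t$ has two-sided Gaussian bounds, and for some $\theta_0>0$
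\begin{equation}\label{nash}
|p_t(x,y)-p_{t'}(x',y)|\lesssim(|z-z'|/\sqrt t)^{\theta_0}q_t(x,y)\qquad\text{if }|z-z'|\le\sqrt t/2 .
\end{equation}
Also $p_t\lesssim e^{-t}$ for $t\ge1$. If two metrics agree on $B(x,R)$, the maximum principle shows that their kernels $p_t(x,\cdot)$ differ by $O(R^{-3})$ for $t\le R^2$. We call this \emph{locality}.

Put $\sigma=\frac12+\eps$ and
\[
\|\phi\|_h=\sup_{0<\tau\le h}\tau^{\sigma/2}\|e^{-\tau P}\phi\|_\infty\le h^{\sigma/2}\|\phi\|_\infty .
\]
These norms are equivalent for different $h$, and $\cC=\cC^{-\sigma}$ is the completion of $C(M)$ for them. It embeds in $H^{-1}$, and by \eqref{nash} it contains $L^\infty$ compactly. As $h\to0$, $\|\phi\|_h\to0$ uniformly on compact subsets of $\cC$. The filtration of $\xi$ is $(\cF_t)$.

\section{Long time well-posedness}\label{S2}

For fixed $r$, Equation \eqref{spde} has a unique global mild solution, by Picard iteration in the norm $\sup_tt^{\sigma/2}\|u(t)\|_\infty$ and the maximum principle. The issue is uniformity in $r$.

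\subsection{The linear flow and two Picard terms}
The intrinsic counterterms are the bounded functions
\begin{gather*}
\fa_r(x)=K_{2r}(x,x),\qquad \fb_r(x)=6\int_0^\infty B_\tau(x)\,d\tau,\\
\text{where}\quad K_\tau=\int_\tau^\infty p_s\,ds,\qquad B_\tau(x)=\int p_\tau(x,y)K_{\tau+2r}(x,y)^2dy .
\end{gather*}
With $V_r=3(a_r-\fa_r)-3(b_r-\fb_r)$, Equation \eqref{spde} becomes
\begin{equation}\label{spde2}
(\partial_t+P-V_r)u=\sqrt2\,\xi_r-(u^3-3\fa_ru)-3\fb_ru .
\end{equation}
Fix $\vartheta\in(0,1/6]$. We measure a potential $V$ by
\begin{align*}
m_\ell[V](x)&=\ell^{-1}\sup\Big\{\Big|\int V\zeta\Big|:\ \operatorname{supp}\zeta\subset B(x,\ell),\ \|\zeta\|_\infty+\ell^{-1/2}\|\nabla\zeta\|_{L^2}\le1\Big\},\\
[V]_L&=\sup_{\ell\le R\le L}\Big(\frac L\ell\Big)^{\vartheta}\frac R\ell\,\big\|m_\ell[V]\big\|_{(R)},\qquad
\|f\|_{(R)}=\sup_x\Big(R^{-3}\int_{B(x,R)}|f|^{3/2}\Big)^{2/3}.
\end{align*}
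Note that $m_\ell[V](x)\le\ell^{-1}\int_{B(x,\ell)}|V|$. The length $L\le1/2$ is always a power of $2$. The next statement, proved in Section \ref{S6}, is the only place where \eqref{H} enters.

\begin{prop}\label{PV}
Assume \eqref{H} with $0<\delta\le1$ and take $\vartheta=\delta/6$. Then $\sup_r[V_r]_L\to0$ as $L\to0$. For fixed small $L$, $[V_r-V_{r'}]_L\to0$ as $r,r'\to0$.
\end{prop}

In the next three propositions \emph{the constants do not depend on $L$}. This will matter in Section \ref{S7}. The first one is proved in Section \ref{S4}.

\begin{prop}\label{PG}
There are $\eta>0$ and $\theta\in(0,1/10]$ with the following property. Let $V,V'$ be bounded with $[V]_L,[V']_L\le\eta$, and let $G_t=e^{-t(P-V)}$, $G'_t=e^{-t(P-V')}$. For $0<t\le L^2$, $0\le\tau\le L^2$, $t'\le t$ and $R\le L$ one has $0\le G_t\lesssim q_t$ and
\begin{align}
|G_t-G'_t|&\lesssim[V-V']_L(\sqrt t/L)^\vartheta q_t,\label{G1}\\
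\|e^{-\tau P}(G_t-G'_t)\phi\|_\infty&\lesssim[V-V']_L(t+\tau)^{-\sigma/2}\|\phi\|_t,\label{G2}\\
|G_t(x,y)-G_{t'}(x',y)|&\lesssim(|z-z'|/\sqrt t)^{2\theta}\big(q_t(x,y)+q_{t'}(x',y)\big),\label{G3}\\
\|e_t\|_{(R)}&\lesssim(\sqrt t/L)^\vartheta\sqrt t/R,\qquad e_t(x):=\textstyle\int|G_t-p_t|(x,y)\,dy .\label{G4}
\end{align}
In \eqref{G3} the kernels are zero at negative times.
\end{prop}

We fix $0<\eps\le\theta/10$ and set
\[
\kappa=\eps/10,\qquad \alpha_i=i(1-\sigma)-\sigma/2\quad(i=1,2,3).
\]
So $\alpha_1,\alpha_2,\alpha_3$ are slightly below $\frac14,\frac34,\frac54$, and $\alpha_3-6\kappa>\frac98$. One has $\|e^{-hP}\phi\|_h\le2^{-\sigma/2}\|\phi\|_{2h}$. Taking $V'=0$ above and decreasing $\eta$, we may therefore assume that for $h\le L^2$
\begin{equation}\label{num}
\tfrac12\le G_h1\le1.01,\qquad\|G_h\phi\|_\infty\le2h^{-\sigma/2}\|\phi\|_h,\qquad\|G_h\phi\|_h\le0.9\,\|\phi\|_{2h}.
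\end{equation}

From now on $V=V_r$ and $[V_r]_L\le\eta$. On an interval $I=[s,s+h]$ with $h\le L^2$, define
\begin{gather*}
\cI f(t)=\int_s^tG_{t-t'}f(t')\,dt',\qquad Z_{[s,t]}=\sqrt2\,\cI\xi_r(t),\qquad u_0(t)=G_{t-s}\phi+Z_{[s,t]},\\
H_2=u_0^2-\fa_r,\qquad H_3=u_0^3-3\fa_ru_0,\\
U^1_I(\phi)=-\cI H_3(s+h),\qquad U^2_I(\phi)=3\,\cI\big(H_2\,\cI H_3-\fb_ru_0\big)(s+h).
\end{gather*}
Write $U^i_I(\phi)=\sum_{k=0}^{2i+1}T^{i,k}_I(\phi,\dots,\phi)$ with symmetric multilinear maps $T^{i,k}_I$. They are independent of $\cF_s$. The following is proved in Section \ref{S5}.

\begin{prop}\label{PT}
For $p<\infty$, $h'\le1$ and deterministic $f_j\in\cC$,
\begin{equation}\label{Tb}
\Big\|\,\|T^{i,k}_I(f_1,\dots,f_k)\|_\infty\Big\|_{L^p(\PP)}\lesssim h^{\alpha_i-\kappa}\prod_j\|f_j\|_h,\qquad
\Big\|\sup_{t\in I}\|Z_{[s,t]}\|_{h'}\Big\|_{L^p(\PP)}\lesssim h'^{\,4\kappa}.
\end{equation}
If $i=1$ and $k\le2$, the first bound gains a factor $h^{5\kappa}$. If $L$ is fixed and $[V_r-V_{r'}]_L\to0$ as $r,r'\to0$, the differences between the objects with parameters $r$ and $r'$ satisfy \eqref{Tb} with an extra factor $\fe=\fe(r,r')\to0$.
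\end{prop}

A prime will refer to the parameter $r'$. We increase $\fe$ so that $\fe>[V_r-V_{r'}]_L$ and $\|(G_h-G_h')\phi\|_h\le\fe\|\phi\|_h/100$.

\subsection{The local expansion}
We compare a solution with its Picard expansion by induction on dyadic time intervals. This follows Davie's treatment of rough differential equations \cite{Da} and is close in spirit to Kupiainen's renormalization group \cite{Ku}. As in L\^e's stochastic sewing \cite{Le}, we use the independence of the future noise from the past.

For a solution $u$ of \eqref{spde2} with $\cF_0$-measurable initial condition, define $N_I$ and $\cR_I$ by
\begin{equation}\label{step}
u(s+h)=G_hu(s)+Z_I+N_I,\qquad N_I=U_I^1(u(s))+U_I^2(u(s))+\cR_I .
\end{equation}
Attach to each dyadic $I=[s,s+h]\subset[0,1]$ with $h\le L^2$ a list of at most $100$ $\cF_s$-measurable elements of $\cC$. Call $I$ \emph{good} if $\|Z_I\|_h\le h^{3\kappa}$, $\sup_{t\le L^2}\|Z_{[0,t]}\|_h\le h^{3\kappa}$ and
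\begin{equation}\label{good}
\|T_I^{i,k}(f_1,\dots,f_k)\|_\infty\le h^{\alpha_i-2\kappa}\prod_j\|f_j\|_h
\end{equation}
for all $f_j$ in the list, with the gain $h^{5\kappa}$ when $i=1$, $k\le2$. When two solutions $u,u'$ are compared, we require this for both parameters, and for the differences with the factor $\fe$.

Condition on $\cF_s$ and apply Proposition \ref{PT} and Markov's inequality. This shows that $I$ is good with probability $1-O(h^n)$ for every $n$. Fix a small dyadic constant $h_0$. By a union bound, there is a random dyadic $h_*\le h_0\wedge L^2$ such that all dyadic intervals of length at most $h_*$ are good, and
\begin{equation}\label{hstar}
\PP(h_*<h)\lesssim_nh^n\qquad(h\le h_0\wedge L^2),
\end{equation}
uniformly in $r$ and in the lists. Below, $T^{i,k}_I$ is only evaluated at boundedly many $\cF_s$-measurable arguments, and we let these form the list of $I$.

\begin{prop}\label{PL}
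Let $I=[s,s+h]$ be dyadic, with $h\le h_*$ and $\|u(s)\|_h\le1$. Then both halves of $I$ satisfy the same hypothesis, and
\[
\|\cR_I\|_\infty\le h^{9/8}.
\]
If $u'$ also satisfies the hypothesis, and $\Delta_I=\|u(s)-u'(s)\|_h+\fe$, then $\|\cR_I-\cR'_I\|_\infty\le h^{17/16}\Delta_I$, and $\Delta_J\le1.02\,\Delta_I$ for both halves $J$ of $I$.
\end{prop}

\begin{proof}
By \eqref{good}, the bound on $\cR_I$ implies
\begin{equation}\label{Nb}
\|N_I\|_\infty\lesssim h^{\alpha_1-2\kappa},\qquad\|N_I-U^1_I(u(s))\|_\infty\lesssim h^{\alpha_2-2\kappa}.
\end{equation}
Likewise the bound on $\cR_I-\cR_I'$ implies \eqref{Nb} for the differences, with the factor $\Delta_I$.

Fix $r$ and the realization. Then $\fa_r$, $\fb_r$ and $Z$ are bounded. On bounded sets for the norm $\sup_{t\in I}(t-s)^{\sigma/2}\|\cdot\|_\infty$, the nonlinear part of the Picard map is $O(h^{1-\sigma})$, as are its derivatives, and the $\fb_r$ term is $O(h)$. Two iterations give $\|\cR_I\|_\infty\le C_{r,\omega}h^{\alpha_3}$. Since $\fe>0$, both remainder bounds hold for all sufficiently short intervals.

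Assume them at length $h$. Let $I=I_1\cup I_2$ have length $2h$, and put
\[
\phi=u(s),\qquad\phi_0=G_h\phi+Z_{I_1},\qquad N=N_{I_1},\qquad\widetilde N=N-U^1_{I_1}(\phi).
\]
These are $\cF_{s+h}$-measurable. By \eqref{Nb}, $\|N\|_h\lesssim h^{1-\sigma-2\kappa}$ and $\|\widetilde N\|_h\lesssim h^{2-2\sigma-2\kappa}$. By \eqref{num}, $u(s+h)=\phi_0+N$ satisfies $\|u(s+h)\|_h\le1$ if $h_0$ is small. So the induction hypothesis applies to $I_2$. Splitting the time integrals at $s+h$ gives
\[
U_I^1(\phi)=G_hU^1_{I_1}(\phi)+U^1_{I_2}(\phi_0),\qquad
U_I^2(\phi)=G_hU^2_{I_1}(\phi)+U^2_{I_2}(\phi_0)+DU^1_{I_2}(\phi_0)U^1_{I_1}(\phi).
\]
Hence $\cR_I=G_h\cR_{I_1}+\cR_{I_2}+\Theta$, where, with $U^i=U^i_{I_2}$,
\[
\Theta=\big[U^1(\phi_0+N)-U^1(\phi_0)-DU^1(\phi_0)N\big]+DU^1(\phi_0)\widetilde N+\big[U^2(\phi_0+N)-U^2(\phi_0)\big].
\]
By \eqref{good}, $\|\Theta\|_\infty\lesssim h^{\alpha_3-6\kappa}$. Thus $\|\cR_I\|_\infty\le2.01h^{9/8}+Ch^{\alpha_3-6\kappa}\le(2h)^{9/8}$.

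For two solutions we have $\Delta_{I_1}\le\Delta_I$, $\|\phi_0-\phi_0'\|_h\lesssim\Delta_I$ and
\[
\Delta_{I_2}\le0.9\|\phi-\phi'\|_{2h}+(1.01+h^{3\kappa})\fe+Ch^{1-\sigma-2\kappa}\Delta_I\le1.02\,\Delta_I .
\]
Multilinearity gives $\|\Theta-\Theta'\|_\infty\lesssim h^{\alpha_3-6\kappa}\Delta_I$, and \eqref{G1} gives $\|(G_h-G_h')\cR'_{I_1}\|_\infty\lesssim\fe h^{9/8}$. The induction closes because $1.01+1.02<2^{17/16}$.
\end{proof}

Let $I$ be as in the proposition and let $t\in I$ be a dyadic point. Cut $[s,t]$ into dyadic intervals $J$ of distinct lengths. Then
\begin{equation}\label{chain}
u(t)=G_{t-s}u(s)+Z_{[s,t]}+\sum_JG_{t-\max J}N_J .
\end{equation}
The sum is $O(h^{\alpha_1-2\kappa})$ in $L^\infty$. By continuity this bound extends to all $t\in I$.

\subsection{Coming down from infinity and convergence}
Until the end of Section \ref{S3} we assume \eqref{H}, with $\delta\le1$ without loss of generality. We fix $L$ with $\sup_r[V_r]_L\le\eta$, and constants, including $h_0$, may now depend on $L$. Put $T_0=L^2$, $Z(t)=Z_{[0,t]}$ and $v=u-Z$. The next bound is of the type found in \cite{MW}. We derive it from the local theory, a strategy formalized by Chevyrev \& Gubinelli \cite{CG}.

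\begin{prop}\label{PC}
For $0<t\le T_0$ one has $\|v(t)\|_\infty\lesssim t^{-1/2}+h_*^{-\sigma/2}$, uniformly in $r$ and in the initial condition.
\end{prop}

\begin{proof}
Let $\Phi$ be the multiple of $\int_0^\infty e^{-t/T_0}G_t1\,dt$ with maximum $1$. By \eqref{num}, $c=\min\Phi^2$ is bounded below uniformly in $r$. Moreover $(P-V_r)\Phi\ge-\Phi/T_0$. Write $|f|_\Phi=\|f/\Phi\|_\infty$.

Let $[s,s+h]$ be dyadic with $h\le h_*$. Assume $|v(s)|_\Phi\le y$, where $\frac14\le h^{\sigma/2}y\le\frac12$. Then $\|u(s)\|_h\le1$. In \eqref{step}, every term of $N_I$ other than $T_I^{1,3}(v(s),v(s),v(s))$ is $O(h^{\alpha_1+\kappa})$. Let $\bar v$ solve $(\partial_t+P-V_r)\bar v=-\bar v^3$ with $\bar v(0)=v(s)$. At time $h$ it differs by $O(h^2y^5)=O(h^{\alpha_2})$ from its first Picard iterate. Therefore
\[
v(s+h)=\bar v(h)+O(h^{\alpha_1+\kappa}).
\]
By comparison $|\bar v(t)|\le\bar y(t)\Phi$, where $\bar y'=\bar y/T_0-c\bar y^3$ and $\bar y(0)=y$. Since $hy^3\asymp h^{\alpha_1}$, we get for small $h_0$
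\begin{equation}\label{down}
|v(s+h)|_\Phi\le y-chy^3/4 .
\end{equation}

Let $y(t)=(2/ct)^{1/2}+h_*^{-\sigma/2}$. It is convex and $y'\ge-cy^3/4$. Divide $[2^{-k},2^{1-k}]\subset(0,T_0]$ into intervals of length $h$, the largest dyadic number with $h^{\sigma/2}y(2^{-k})\le\frac12$. Then $h\le h_*\wedge2^{-k}$, and $\frac14\le h^{\sigma/2}y(t)\le\frac12$ on $[2^{-k},2^{1-k}]$. By \eqref{down}, the inequality $|v(t)|_\Phi\le y(t)$ propagates from each grid point to the next. It holds near $0$, where $v(t)=O_{r,\omega}(t^{-\sigma/2})$. Between grid points use \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $r,r'\to0$, and let the $\cF_0$-measurable initial conditions $\phi,\phi'$ converge in probability in $\cC$ to the same limit. We show that
\begin{equation}\label{cauchy}
\sup_{t\le T_0}\|u(t)-u'(t)\|_\cC\to0\quad\text{in probability.}
\end{equation}
Iterating over intervals of length $T_0$ then proves the theorem.

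Choose a dyadic $t_1$ so small that the event $\{h_*\ge t_1,\ \|\phi\|_{t_1},\|\phi'\|_{t_1}\le\frac14\}$ has probability close to $1$. Take a deterministic dyadic $h$ much smaller than $t_1$. On this event $\|u(kh)\|_h,\|u'(kh)\|_h\le1$ for all $kh\le T_0$. For $kh\le t_1$ this follows from \eqref{chain} on $[0,t_1]$ and \eqref{num}. For $kh\ge t_1$ it follows from Proposition \ref{PC}.

So Proposition \ref{PL} applies to each $I=[kh,(k+1)h]$. A dyadic $J\subset I$ of length $2^{-n}h$ has $\|N_J-N_J'\|_\infty\lesssim|J|^{\alpha_1-2\kappa}1.02^n\Delta_I$, which is summable in $n$. Now \eqref{chain}, \eqref{G1} and \eqref{G2} give
\[
\sup_{t\in I}\|u(t)-u'(t)\|_\cC\lesssim_h\Delta_I+\sup_{t\in I}\|Z_{[kh,t]}-Z'_{[kh,t]}\|_\cC .
\]
There are finitely many intervals $I$ and $\fe\to0$, so \eqref{cauchy} follows.
\end{proof}

\section{The invariant measure}\label{S3}

\subsection{Existence and uniqueness}
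Let $\mathcal P^r_t$ be the Markov semigroup of \eqref{spde}, and let $\mathcal P_tF(\phi)=\E F(u(t))$ for the limit process. Take $F$ bounded and continuous. By \eqref{cauchy}, $\mathcal P_tF$ is continuous and $\mathcal P^r_tF\to\mathcal P_tF$ uniformly on compact sets. Hence the Markov property passes to the limit. By Proposition \ref{PC} and \eqref{hstar}, the limit satisfies
\begin{equation}\label{dec}
u(T_0)=Z^0+v,\qquad Z^0=\lim_{r\to0}Z(T_0),\qquad\E\|v\|_\infty^p\le C_p,
\end{equation}
whatever the initial condition. So the laws of $u(t)$, $t\ge T_0$, are tight. The Krylov--Bogoliubov argument gives an invariant measure $\mu$.

For uniqueness we use an order coupling, as in Butkovsky \& Scheutzow \cite{BS}. Take two solutions $u,\tilde u$ with the same $r$ and the same noise, and let $I=[T_0-h,T_0]$. Add the constant force $h^{-5/4}$ to the equation for $u$ during $I$. On $[s,t]\subset I$ this adds $h^{-5/4}\int_0^{t-s}G_\tau1\,d\tau$ to $Z_{[s,t]}$. Proposition \ref{PT} remains true with this change (see the end of Section \ref{S5}), and hence so does Proposition \ref{PL}. Call the forced solution $\hat u$. By \eqref{step}, \eqref{Nb} and Proposition \ref{PC}, there is a constant $A$ such that, for all small $h$, with probability at least $3/4$,
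\[
\hat u(T_0)-\tilde u(T_0)\ge\tfrac12h^{-1/4}-A\ge0 .
\]
Fix such an $h$. It does not depend on $r$ or on the initial conditions.

Let $F$ be increasing with values in $[0,1]$. If $\E F(\tilde u(T_0))\ge\frac12$, then $\E F(\hat u(T_0))\ge\frac14$. The force is a Cameron--Martin shift of $\xi$ of bounded norm, so the Cauchy--Schwarz inequality gives $\E F(u(T_0))\ge c$, for a constant $c\in(0,\frac12]$. Thus the oscillation of $\mathcal P^r_{T_0}F$ is at most $1-c$. By the comparison principle $\mathcal P^r_{T_0}F$ is again increasing. Iterating and letting $r\to0$, the oscillation of $\mathcal P_{nT_0}F$ is at most $(1-c)^n$ for continuous increasing $F$. Such functions determine a probability measure on $\cC$, so $\mu$ is unique.

\subsection{Non-triviality}
As in \cite{GuH,BDFT} we examine a fourth cumulant, denoted by $\mathsf c_4$. Suppose that $\mu$ is Gaussian. Start $u_r$ from an independent $\phi$ with law $\mu$. Fix $x\in M$, a small dyadic $h$ and $r\le h$. With $I=[0,h]$ put
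\[
Y=G_hu_0(h)(x),\qquad X=G_hu_r(h)(x)=Y+G_hN_I(x).
\]
By \eqref{dec} and \eqref{hstar}, the hypothesis of Proposition \ref{PL} fails with probability $O(h^n)$ for every $n$. By Proposition \ref{PC}, $\|N_I\|_\infty$ is $O(h^{-1/2})$ in every $L^p(\PP)$. So \eqref{Nb} holds in every $L^p(\PP)$. Also $\|Y\|_{L^p}\lesssim h^{-\sigma/2}$.

The pair $(Y,u_0)$ is Gaussian, so $\mathsf c_4(Y,Y,Y,H_3(z))=6\Gamma(z)^3$ with $\Gamma(z)=\operatorname{Cov}(Y,u_0(z))$. By multilinearity,
\[
\mathsf c_4(X)=-24\int_0^h\!\!\int G_{2h-t}(x,y)\Gamma(t,y)^3dy\,dt+O(h^{-4\eps-4\kappa}).
\]
The noise contributes $2\int_0^t(G_{2h-s}e^{-2rP}G_{t-s})(x,y)ds\ge0$ to $\Gamma(t,y)$. By \eqref{G1} and the Gaussian lower bound, this is $\gtrsim h^{-1/2}$ when $t\ge h/2$ and $d(x,y)\le\sqrt h$. In that region $G_{2h-t}(x,y)\gtrsim h^{-3/2}$. The initial condition contributes at least $-Ct^{-\sigma/2}$ to $\Gamma$, by \eqref{dec}, because $Z^0$ has a nonnegative covariance kernel. Hence $\mathsf c_4(X)\le-ch^{-1/2}$ for small $h$, uniformly in $r$.

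As $r\to0$, \eqref{G2} shows that $X$ converges, with all its moments, to a continuous linear functional of $u(h)$. Since $u(h)$ has law $\mu$, we get $\mathsf c_4(X)\to0$. This contradiction completes the proof of Theorem \ref{T2}.

\section{The heat flow with a singular potential}\label{S4}

We prove Proposition \ref{PG} by a Kato class argument, compare \cite{AS}. An energy inequality lets it see the cancellations in $V$. If $B(x,\ell)\subset B(y,\ell')$ and $\ell\le\ell'\le2\ell$, then $m_\ell[W](x)\lesssim m_{\ell'}[W](y)$. Hence
\begin{equation}\label{msup}
\|m_\ell[W]\|_\infty\lesssim[W]_L(\ell/L)^\vartheta\qquad(\ell\le L/\sqrt2).
\end{equation}
We also use $\|q_{R^2}*|f|^{3/2}\|_\infty\lesssim\|f\|^{3/2}_{(R)}$ and $\|q_\tau*f\|_{(R)}\lesssim\|f\|_{(R)}$. They follow from a covering by balls and Jensen's inequality.

\begin{lem}\label{LD}
Let $[V]_L,[V']_L\le1$ and $t\le L^2$, and suppose $G_s\le Aq_s$ for $s\le t$. Let $f$ solve $(\partial_s+P-V')f=0$ on $(0,t)$ with $|f|\le F$, where $F(s,y)$ is either $q_s(y,x')$ or $s^{-\sigma/2}$. Put $\ell_s=\sqrt{s\wedge(t-s)}$. For bounded $W$,
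\[
\Big|\int_0^tG_{t-s}(Wf(s))(x)\,ds\Big|\lesssim A\int_0^t\!\!\int q_{t-s}(x,y)\,\ell_s^{-2}m_{\ell_s}[W](y)\,F(s,y)\,dy\,ds .
\]
\end{lem}

\begin{proof}
Cut $(0,t)$ into intervals $J$ on which $\ell\le\ell_s\le2\ell$ and $|J|\asymp\ell^2$. Write $1=\ell^{-3}\int\chi_y\,dy$, with $\chi_y$ supported in $B(y,\ell/4)$ and $|\chi_y|+\ell|\nabla\chi_y|\lesssim1$. On the cylinder over $B(y,\ell)$ whose times are within $\ell^2/2$ of $J$, the functions $F$ and $q_{t-s}(x,\cdot)$ are comparable to constants $\bar F$ and $\bar q$.

Test the equation for $f$ against $\chi^2f$, where $\chi$ is a cut-off for this cylinder. By \eqref{msup},
\[
\Big|\int V'\chi^2f^2\Big|\lesssim\ell\bar F^2+\ell^{1/2}\bar F\|\nabla(\chi f)\|_{L^2}.
\]
Absorbing the gradient gives $\int_J\int_{B(y,\ell/4)}|\nabla f|^2\lesssim\ell^3\bar F^2$. The same holds for $G_{t-s}(x,\cdot)$, with $A\bar q$ in place of $\bar F$. Apply the definition of $m_\ell[W](y)$ to $\zeta=\chi_yG_{t-s}(x,\cdot)f(s)$. It gives $\int_J|\int W\zeta|\,ds\lesssim\ell^3m_\ell[W](y)A\bar q\bar F$. Integrate in $y$ and sum over $J$.
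\end{proof}

\begin{proof}[Proof of Proposition \ref{PG}]
Since $V$ is bounded, $G_t\ge0$ and $A=\sup_{t\le L^2}\sup G_t/q_t$ is finite. We use Duhamel's formula
\[
G_t-G_t'=\int_0^tG_{t-s}(V-V')G_s'\,ds
\]
and the bound $\int_0^t\ell_s^{-2}(\ell_s/L)^\vartheta ds\lesssim(\sqrt t/L)^\vartheta$. With $V'=0$, Lemma \ref{LD} and \eqref{msup} give $A\le C+C\eta A$. So $A\lesssim1$ for small $\eta$, and the same computation gives \eqref{G1}.

Integrating the bound of the lemma in $x'$ gives $e_t\lesssim\int_0^t\ell_s^{-2}\,q_{t-s}*m_{\ell_s}[V]\,ds$. This yields \eqref{G4} for $R\ge\sqrt t$. For smaller $R$ use \eqref{G1}.

For \eqref{G2}, let $\|\phi\|_t=1$ and take $f(s)=G'_s\phi$. If $|f|\lesssim s^{-\sigma/2}$, the lemma bounds the left side by a multiple of
\[
[V-V']_L\int_0^t\frac{(\ell_s/L)^\vartheta}{\ell_s\sqrt{\tau+t-s}}\,s^{-\sigma/2}ds\lesssim[V-V']_L(t+\tau)^{-\sigma/2}.
\]
The assumption on $f$ holds when $V'=0$. That case then shows that it holds for every $V'$.

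Finally put $\lambda=|z-z'|/\sqrt t$. The bound \eqref{G3} is trivial unless $\lambda$ is small. In that case let $s=\lambda t$, and write $G_t=G_sG_{t-s}$ and $G_{t'}=G_{s-t+t'}G_{t-s}$. By \eqref{G1}, replacing the first factors by $p_s$ and $p_{s-t+t'}$ costs $O(\lambda^{\vartheta/2}q_t)$. By \eqref{nash}, the remaining difference is $O(\lambda^{\theta_0/2}q_t)$.
\end{proof}

\section{Stochastic bounds}\label{S5}

We prove Proposition \ref{PT}. Take $I=[0,h]$. By polarization it suffices to bound $U^i_I(\phi)$ for $\|\phi\|_h\le1$. Write $u_0=\psi+Z$ with $\psi(t)=G_t\phi$. The covariance of $Z$ is
\[
C(z,z')=2\int_0^{t\wedge t'}(G_{t-s}e^{-2rP}G_{t'-s})(x,x')\,ds .
\]
The counterterms differ from the exact contractions by
\[
\rho_1(z)=\fa_r(x)-C(z,z),\qquad\rho_2(z)=6\int_{0<t'<t}G_{t-t'}(x,x')C(z,z')^2dz'-\fb_r(x).
\]

\subsection{Bounds on the kernels}
\begin{lem}\label{LK}
There is a function $D\ge0$, with $\|D\|_{(R)}\lesssim1/R$ for $R\le L$, such that for $t'\le t$
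\begin{gather*}
|\psi(z)|\lesssim t^{-\sigma/2},\qquad|\psi(z)-\psi(z')|\lesssim|z-z'|^{2\theta}t'^{-\sigma/2-\theta},\\
0\le C(z,z')\lesssim|z-z'|^{-1}\wedge h|z-z'|^{-3},\\
|C(z,z'')-C(z',z'')|\lesssim|z-z'|^{2\theta}\big(|z-z''|\wedge|z'-z''|\big)^{-1-2\theta},\\
|\rho_1(z)|\lesssim t^{-1/2}+D(x),\qquad|\rho_2(z)|\lesssim|\log t|.
\end{gather*}
\end{lem}

\begin{proof}
The bounds on $\psi$ follow from \eqref{num} and \eqref{G3}, since $\psi(t)=G_{t-t'/2}\psi(t'/2)$. The integrand of $C$ is at most a multiple of $q_{t+t'-2s+2r}(x,x')\lesssim(\sqrt{t-s}+|z-z'|)^{-3}$. This gives the size bound on $C$ and, together with \eqref{G3}, the H\"older bound. Next,
\begin{equation}\label{rho1}
\rho_1(z)=K_{2t+2r}(x,x)-2\int_0^t\big\langle(G_s-p_s)(x,\cdot),e^{-2rP}(G_s+p_s)(x,\cdot)\big\rangle\,ds .
\end{equation}
So we can take $D=\int_0^{L^2}s^{-3/2}e_s\,ds$, by \eqref{G4}.

Let $\tau=t-t'$. For $V=0$ the covariance would be $K_{\tau+2r}-K_{t+t'+2r}$. By \eqref{G1}, $C$ differs from it by $O(\tau^{-1/2}(\sqrt\tau/L)^\vartheta)$. Hence
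\begin{equation}\label{rho2}
\int\big|G_\tau C^2-p_\tau K_{\tau+2r}^2\big|\,dx'\lesssim\tau^{-1}(\sqrt\tau/L)^\vartheta+(\tau t)^{-1/2}.
\end{equation}
The integral of the right side over $\tau\in(0,t)$ is bounded, and $\int_t^\infty B_\tau\,d\tau\lesssim|\log t|$.
\end{proof}

Put $w(z)=t^{-\sigma/2}+h^{-\eps/2}D(x)^{1/2}$. The main estimate will use only the following weaker bounds:
\begin{equation}\label{W}
\begin{gathered}
|G_t|\lesssim q_t,\quad|\psi|\lesssim t^{-\sigma/2},\quad|\rho_1|\lesssim w^2,\quad|\rho_2|\lesssim t^{1-2\sigma},\quad|C|\lesssim|z-z'|^{-2\sigma},\\
|\psi(z)-\psi(z')|\lesssim\frac{|z-z'|^\theta}{t'^{(\sigma+\theta)/2}},\qquad
|C(z,z'')-C(z',z'')|\lesssim\frac{|z-z'|^\theta}{(|z-z''|\wedge|z'-z''|)^{2\sigma+\theta}} .
\end{gathered}
\end{equation}
Set $\fD(z_1,z_2)=w(z_1)w(z_2)+|z_1-z_2|^{-2\sigma}$. Let $\nu_j(t,y)=\mathbf 1_{J_j}(t)q_{T_j-t}(x_j,y)$, where $J_j\subset[0,T_j]\subset[0,h]$ are intervals. Then
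\begin{equation}\label{basic}
\iint\nu_1(z_1)\nu_2(z_2)\fD(z_1,z_2)^n\,dz_1dz_2\lesssim(|J_1||J_2|)^{1-n\sigma/2}\qquad(n\le3).
\end{equation}
Indeed $\int q_\tau(x,y)w(t,y)^ndy\lesssim t^{-n\sigma/2}+\tau^{-n\sigma/2}$ for $\tau\le h$. The space integrals of the other term are $\lesssim(T_1-t_1)^{-n\sigma/2}|t_1-t_2|^{-n\sigma/2}$. Both can be integrated in time because $3\sigma/2<1$.

\subsection{The chaos estimates}
Write $U^i_I=\cI F_i(h)$. Let $\nu$ satisfy $|\nu(t,y)|\lesssim\mathbf 1_J(t)q_{T-t}(x_0,y)$, with $J\subset[0,T]\subset[0,h]$. We claim that
\begin{equation}\label{var}
\E\langle F_i,\nu\rangle^2\lesssim h^{2\alpha_i}(|J|/h)^{2\alpha_1}.
\end{equation}

Say that a field $\Xi(z,z')$ has degree $(n,n')$ if it is a finite sum of terms $c(z,z')\,{:}Z(z)^jZ(z')^{j'}{:}$ with $j\le n$, $j'\le n'$ and $|c|\lesssim w(z)^{n-j}w(z')^{n'-j'}$. Symmetrization decreases the norm of a tensor. So for any kernel $k$,
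\[
\E\langle\Xi,k\rangle^2\lesssim\int|k(z_1,z_1')k(z_2,z_2')|\,\fD(z_1,z_2)^n\fD(z_1',z_2')^{n'} .
\]
The fields $H_2={:}u_0^2{:}-\rho_1$ and $H_3={:}u_0^3{:}-3\rho_1u_0$ have degrees $(2,0)$ and $(3,0)$. Thus \eqref{basic} gives \eqref{var} for $i=1$. For $i=2$ we use Wick's formula, with $\diamond$ the Wick product:
\[
H_2(z)H_3(z')=H_2(z)\diamond H_3(z')+6C(z,z')\,u_0(z)\diamond H_2(z')+6C(z,z')^2u_0(z').
\]
It is tested against $\nu(z)G_{t-t'}(x,x')$.

\emph{No contraction.} The degree is $(2,3)$. Apply \eqref{basic} in the primed variables, then in the unprimed ones. The result is $h^{2-3\sigma}|J|^{2-2\sigma}$.

\emph{One contraction.} The degree is $(1,2)$, and the kernel is bounded by $|\nu(z)|q_{t-t'}(x,x')(t-t')^{-\sigma}$. Its marginals are bounded by $h^{1-\sigma}|\nu(z)|$ and by $|J|^{1-\sigma}q_{T-t'}(x_0,x')$. Use $ab^2\le a^3+b^3$ on the factors $\fD$, and then \eqref{basic}. The result is $h^{2-2\sigma}|J|^{2-3\sigma}+|J|^{2-2\sigma}h^{2-3\sigma}$.

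\emph{Two contractions.} Together with the term $-\fb_ru_0$ they give
\[
\rho_2(z)u_0(z)+6\int G_{t-t'}(x,x')C(z,z')^2\big(u_0(z')-u_0(z)\big)dz' .
\]
By \eqref{W}, the parts containing $\psi$ are $O(t^{1-5\sigma/2})$, so they contribute $|J|^{2\alpha_2}$. The term $\rho_2Z$ contributes $\int_{J^2}(t_1t_2)^{1-2\sigma}|t_1-t_2|^{-\sigma}\lesssim|J|^{2\alpha_2}$. For the last part, \eqref{W} bounds the covariance of $Z(z_1')-Z(z_1)$ and $Z(z_2')-Z(z_2)$ by
\[
\big(|z_1-z_1'||z_2-z_2'|\big)^{\theta/2}\sum_{s_j\in\{t_j,t_j'\}}|s_1-s_2|^{-\sigma-\theta/2}.
\]
After the space integrations, the lags $\tau_j=t_j-t_j'$ carry the weights $\tau_j^{-2\sigma+\theta/4}$. These are integrable because $\eps<\theta/8$. Integrate over $t_1,t_2\in J$ at fixed lags, and then over the lags. The result is $|J|^{2-\sigma-\theta/2}h^{2-4\sigma+\theta/2}$. This proves \eqref{var}.

\subsection{Proof of Proposition \ref{PT}}
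Cut $I$ into the intervals $J_k=[h-2^{1-k}h,h-2^{-k}h]$, $k\ge1$. Then $U_I^i=\sum_kG_{2^{-k}h}f_k$, where each $f_k(x_0)$ has the form $\langle F_i,\nu\rangle$ with $J=J_k$. We have $\|G_\tau f\|_\infty\lesssim\tau^{-3/2p}\|f\|_{L^p}$. So \eqref{var} and hypercontractivity, with $p$ large, give the first bound in \eqref{Tb}.

Each term of $H_3-\psi^3$ contains a factor $Z$ or $\rho_1$. By Lemma \ref{LK}, $C\lesssim h^\eps|z-z'|^{-2\sigma}$ and $|\rho_1|\lesssim h^\eps w^2$. This gives the gain $h^{\eps/2}=h^{5\kappa}$.

By the same lemma, $e^{-\tau P}Z(t)(x)$ has variance $O(\tau^{-1/2})$, and its time increments have variance $O(\tau^{-1/2}(|t-t'|/\tau)^{c})$ for every small $c>0$. Apply Kolmogorov's criterion and the same $L^p$ smoothing, and sum over dyadic $\tau$. This gives the second bound in \eqref{Tb}.

For the differences, replace one factor at a time. It is enough to check that the differences of $G,\psi,\rho_1,\rho_2,C$, and the covariance of $Z-Z'$, satisfy \eqref{W} with a prefactor tending to $0$, possibly for another function $D$.
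\begin{itemize}
\item[--] For $G$ and $\psi$ use \eqref{G1} and \eqref{G2}.
\item[--] By \eqref{G1} and \eqref{G3}, the kernels $G_se^{-(r+r')P}G'_{s'}$ converge uniformly for $s,s'$ bounded away from $0$. So $C$ and the mixed covariance of $Z,Z'$ have a common limit, uniformly away from $z=z'$. By \eqref{rho2}, $\rho_2$ converges uniformly away from $t=0$. Near these singular sets, Lemma \ref{LK} is stronger than \eqref{W} by a power.
\item[--] In \eqref{rho1}, the part $s\le s_0$ of the integral is bounded by a function with norm $\|\cdot\|_{(R)}\lesssim(\sqrt{s_0}/L)^\vartheta/R$. The rest of the integral converges uniformly. The first term converges uniformly after multiplication by $t^\sigma$.
\item[--] The H\"older bounds follow by taking the geometric mean of these size bounds and the H\"older bounds of Lemma \ref{LK}.
\end{itemize}
The second item works with any exponent larger than $1$ in place of $2\sigma$, so it also gives the second bound in \eqref{Tb} for $Z-Z'$.

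Finally, a constant force of size at most $h^{-5/4}$ adds to $\psi$ a function which, by \eqref{G3}, satisfies the bounds on $\psi$ with the gain $h^{\eps/2}$. So \eqref{Tb} is unchanged, as claimed in Section \ref{S3}. \qed

\section{The counterterms of a rough metric}\label{S6}

We work near a compact subset of a chart, and extend $g$ to $\R^3$ by interpolating with the identity through a smooth cut-off. This preserves \eqref{H}. Put $\varrho=\sqrt{\det g}$, $\mathsf A=\varrho g^{-1}$ and $\mathbf g=(\varrho,\mathsf A)$. Let $\tilde p_t$ be the kernel of $e^{t\Delta_g}$ on $\R^3$, and set
\[
E_\lambda(x)=\lambda^3\tilde p_{\lambda^2}(x,x)-(4\pi)^{-3/2}.
\]
We have $a_r=\int_{2r}^\infty(4\pi\tau)^{-3/2}d\tau$. Locality gives $p_\tau(x,x)=\tilde p_\tau(x,x)+O(\tau^{-1/2})$. Hence
\begin{equation}\label{tad}
\fa_r-a_r=2\int_{\sqrt{2r}}^1E_\lambda\,\frac{d\lambda}{\lambda^2}+\text{a bounded, uniformly convergent term}.
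\end{equation}

Let $\zeta$ run over the contour $1+e^{\pm3\pi i/4}\R_+$. Put $\bR=(\zeta\varrho-\operatorname{div}\mathsf A\nabla)^{-1}$ and $\Gamma=\bR\delta_0$. Then
\begin{equation}\label{cont}
\tilde p_1(x,y)=\frac1{2\pi i}\int e^\zeta\,\bR(x,y)\,d\zeta,\qquad\tilde p_1(0,0)=\frac1{2\pi i}\int e^\zeta\Big(\int\Gamma^2\varrho\Big)d\zeta .
\end{equation}
Here space integrals are Lebesgue integrals. Our bounds may grow polynomially in $|\zeta|$, which is harmless in \eqref{cont}. An index $0$ refers to a constant metric $g_0$. With $\bD f=(f,\nabla f)$ and $\bK=\operatorname{diag}(\zeta(\varrho-\varrho_0),\mathsf A-\mathsf A_0)$,
\begin{equation}\label{res}
\bR=\bR_0-\bR\bD^*\bK\bD\bR_0 .
\end{equation}
By the Lax--Milgram lemma, $\bR$ maps $H^{-1}$ to $H^1$. Meyers' theorem \cite{Me} gives $\gamma\in(2,3)$, depending only on the ellipticity, such that $(1-\operatorname{div}\mathsf A\nabla)^{-1}$ maps $W^{-1,\gamma}$ to $W^{1,\gamma}$. Since $L^2\subset W^{-1,\gamma}$, it follows that
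\begin{equation}\label{mey}
\|\bD\bR f\|_{L^\gamma}\lesssim\|f\|_{L^2},\qquad\|\bD\bR\bD^*F\|_{L^\gamma}\lesssim\|F\|_{L^2}+\|F\|_{L^\gamma}.
\end{equation}

\subsection{A second order expansion of the heat kernel}
Let $O_\lambda(x)$ be the $L^\gamma$ mean of $|g(\cdot)-g(x)|$ over $B(x,\lambda)$. For a small $c>0$ define
\[
\Omega_\lambda=\sum_{j\in\mathbb Z}2^{j(1-3/\gamma)}e^{-c2^j}O_{2^j\lambda},\qquad S^2=1+\int_0^\infty O_\lambda^2\,\frac{d\lambda}{\lambda^2}.
\]
The function $S$ is a square function of Strichartz type \cite{Str}. Since $1-3/\gamma>-1/2$, Minkowski's inequality gives
\begin{equation}\label{OS}
\int_0^1\Omega_\lambda^2\,\lambda^{-2}d\lambda\lesssim S^2 .
\end{equation}
The next lemma separates the linear and quadratic responses of the heat kernel. Smith \& Zworski \cite{SZ} used the quadratic term of a heat trace to detect the Sobolev regularity of a potential.

\begin{lem}\label{LE}
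There is a kernel $k(g_0,y)$, even in $y$, with $|k|+|\partial_{g_0}k|\lesssim\bar k(y):=|y|^{-2}e^{-c_1|y|}$, such that
\[
E_\lambda(x)=\int k(g(x),y)\cdot\big(\mathbf g(x+\lambda y)-\mathbf g(x)\big)\,dy+O(\Omega_\lambda(x)^2).
\]
Moreover $|E_\lambda|\lesssim\Omega_\lambda$.
\end{lem}

\begin{proof}
By scaling take $\lambda=1$ and $x=0$, and let $g_0=g(0)$. We may assume that $g=g_0$ on a small ball around $0$. Indeed this modification decreases $\Omega_1(0)$. As the ball shrinks the resolvents converge strongly, and the heat kernels converge pointwise by \eqref{nash}.

With $|y|_0$ the $g_0$-length, we have
\[
\Gamma_0=\frac{e^{-\sqrt\zeta|y|_0}}{4\pi|y|_0},\qquad\Gamma_1:=\bR_0(\varrho_0\Gamma_0)=\frac{e^{-\sqrt\zeta|y|_0}}{8\pi\sqrt\zeta}.
\]
Let $\gamma'$ be the conjugate exponent of $\gamma$. Summing over dyadic annuli gives
\[
\|\bK\bD\Gamma_0\|_{L^{\gamma'}}+\|(\varrho-\varrho_0)\Gamma_0\|_{L^2}+\|\bK\bD\Gamma_1\|_{L^2\cap L^\gamma}\lesssim\Omega_1(0).
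\]
By \eqref{res}, $\Gamma':=\Gamma-\Gamma_0=-\bR\bD^*\bK\bD\Gamma_0$. The dual of the first bound in \eqref{mey} gives $\|\Gamma'\|_{L^2}\lesssim\Omega_1(0)$. Therefore
\[
\int\Gamma^2\varrho=\int\Gamma_0^2\varrho_0+\int\Gamma_0^2(\varrho-\varrho_0)+2\int\Gamma'\Gamma_0\varrho_0+O(\Omega_1(0)^2).
\]
By the symmetry of $\bR$ for the bilinear pairing, and \eqref{res} again,
\[
\int\Gamma'\Gamma_0\varrho_0=-\langle\bK\bD\Gamma_0,\bD\Gamma_1\rangle+\langle\bK\bD\Gamma_0,\bD\bR\bD^*\bK\bD\Gamma_1\rangle .
\]
The last term is $O(\Omega_1(0)^2)$ by \eqref{mey}. Insert this in \eqref{cont}. The constant term is $(4\pi)^{-3/2}$ for every $g_0$. The linear term has a kernel built from $\Gamma_0^2$, $\Gamma_0\Gamma_1$ and $\nabla\Gamma_0\otimes\nabla\Gamma_1$, which are even and satisfy the stated bounds. The linear term is $O(\Omega_1(0))$ and $E_1$ is bounded, so $|E_1|\lesssim\Omega_1$.
\end{proof}

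\subsection{The logarithmic counterterm}
For a constant metric on $\R^3$ and zero mass, the analogue of $B_\tau$ is $B^0_\tau=\tau^{-1}j(2r/\tau)$, whatever the metric. Here $j(s)=j(0)+O(s)$ and $j(s)=O(1/s)$. A Gaussian integration, as in \cite{BDFT}, gives
\[
j(0)=(4\pi)^{-3}\int_1^\infty\!\!\int_1^\infty\frac{ds_1\,ds_2}{(s_1+s_2+s_1s_2)^{3/2}}=(4\pi)^{-3}\,\frac{2\pi}3=\frac1{96\pi^2}.
\]
So $6\int_0^1B_\tau^0\,d\tau-b_r$ converges as $r\to0$. Let $o_\lambda(x)^2$ be the mean of $|g(y)-g(y')|^2$ over $y,y'\in B(x,\lambda)$. For $r\ge0$ put
\[
A_r(x)=2+\sup_{\lambda>\sqrt r}o_\lambda(x)^2/\lambda .
\]

\begin{lem}\label{LB}
For any rough metric, $|\fb_r-b_r|\lesssim\log A_r$. If $A_0(x)<\infty$, then $\fb_r(x)-b_r$ converges as $r\to0$.
\end{lem}

\begin{proof}
Let $g_0$ be a constant metric with heat kernel $p^0$, and let $o=\|(g-g_0)e^{-c|\cdot|}\|_{L^2}$. Test $\tilde p_1-p_1^0$ against normalized bumps of width $\rho\le1$ at $0$ and at $y$. By \eqref{cont} and \eqref{res} the result is $O(\rho^{-7/2}o)$. By \eqref{nash}, removing the bumps costs $O(\rho^{\theta_0})$. Optimizing in $\rho$ gives $\sup_y|\tilde p_1-p_1^0|(0,y)\lesssim o^{2\beta}$ for some $\beta\in(0,1/2)$.

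Let $\tau\le1$ and $A=A_\tau(x)$, and let $g_0$ be the mean of $g$ over $B(x,\sqrt\tau)$. By telescoping over dyadic radii, the mean of $|g-g_0|^2$ over $B(x,\lambda)$ is $O(A\lambda)$ for $\lambda\ge\sqrt\tau$. Scaling and locality now give
\[
|p_s-p_s^0|(x,y)\lesssim s^{-3/2}(A\sqrt s)^\beta\qquad(s\ge\tau).
\]
So $K_{\tau+2r}$ differs from its flat analogue by $O(\tau^{-1/2}(A\sqrt\tau)^\beta)$. By the Gaussian bounds, $\|p_\tau(x,\cdot)\varrho-p_\tau^0(x,\cdot)\varrho_0\|_{L^1}\lesssim(A\sqrt\tau)^{\beta/2}$. Hence
\[
\tau|B_\tau(x)-B_\tau^0|\lesssim1\wedge\big(A_\tau(x)\sqrt\tau\big)^{\beta/2}.
\]
For the first claim integrate this over $[r,1]$, and use $B_\tau,B_\tau^0\lesssim1/r$ on $[0,r]$. The second claim follows by dominated convergence.
\end{proof}

\subsection{Proof of Proposition \ref{PV}}
Let $s=\frac32-\frac3\gamma\in(0,\frac12)$. The fractional Sobolev--Poincar\'e inequality gives
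\[
O_\lambda(x)^2\lesssim\lambda^{-3}\int_{B(x,\lambda)}|g(y)-g(x)|^2dy+\lambda^{2s-3}\iint_{B(x,\lambda)^2}\frac{|g(y)-g(y')|^2}{|y-y'|^{3+2s}}\,dy\,dy' .
\]
Integrate over $x$ in a ball of radius $R$, and over $\lambda\le R$ against $\lambda^{-2}d\lambda$. Both terms are bounded by the energy in \eqref{H} of the doubled ball. The scales $\lambda>R$ contribute $O(R^2)$. Thus
\begin{equation}\label{mor}
\int_{B(x,R)}S^2\lesssim R^{1+\delta}.
\end{equation}

Let $\chi$ be supported in $B=B(x_0,\ell)$, with $\|\chi\|_\infty+\ell^{-1/2}\|\nabla\chi\|_{L^2}\le1$. Pair the linear term of Lemma \ref{LE} with $\chi\varrho$, and symmetrize between $x$ and $x'=x+\lambda y$. Since $k$ is even in $y$ and Lipschitz in $g_0$, the result is bounded by a multiple of
\[
\int_B\!\int\bar k(y)\Big(|g(x)-g(x')|^2+|\chi(x)-\chi(x')|\,|g(x)-g(x')|\Big)dy\,dx .
\]
We have $\int\bar k(y)|g(x)-g(x')|^2dy\lesssim\Omega_\lambda(x)^2$. Therefore
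\begin{equation}\label{pair}
\Big|\int E_\lambda\chi\varrho\Big|\lesssim\|\Omega_\lambda\|_{L^2(B)}^2+\lambda\ell^{1/2}\|\Omega_\lambda\|_{L^2(B)} .
\end{equation}
In \eqref{tad} use \eqref{pair} for $\lambda\le\ell$ and $|E_\lambda|\lesssim\Omega_\lambda$ for $\lambda>\ell$. Then apply the Cauchy--Schwarz inequality and \eqref{OS}. Since $A_0\lesssim S^2$, the other terms of $V_r$ are $O(S^2)$ by Lemma \ref{LB}. We obtain, uniformly in $r$,
\[
m_\ell[V_r]\lesssim Q_\ell+(\ell Q_\ell)^{1/2},\qquad Q_\ell(x)=\ell^{-1}\int_{B(x,C\ell)}S^2 .
\]
By \eqref{mor}, $Q_\ell\lesssim\ell^\delta$, and the mean of $Q_\ell$ over a ball of radius $R\ge\ell$ is $O(\ell^2/R^2)$. Hence
\begin{equation}\label{mV}
\|m_\ell[V_r]\|_{(R)}\lesssim\ell^{\delta/3}(\ell/R)^{4/3}+\ell^{1/2}\ell/R\lesssim\ell^{2\vartheta}\,\ell/R ,
\end{equation}
and so $[V_r]_L\lesssim L^{2\vartheta}$.

Finally $\fb_r-b_r$ converges in $L^1$, by Lemma \ref{LB} and dominated convergence. Also $\int_0^{\lambda_0}\Omega_\lambda^2\lambda^{-2}d\lambda\to0$ in $L^1_{\rm loc}$ as $\lambda_0\to0$. By \eqref{pair}, $m_\ell[V_r-V_{r'}]\to0$ uniformly in $x$ and in $\ell\ge\ell_0$, for every $\ell_0>0$. The scales $\ell<\ell_0$ contribute $O(\ell_0^\vartheta)$ to $[V_r-V_{r'}]_L$, by \eqref{mV}. \qed

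\section{Failure of universality}\label{S7}

Here $\vartheta=1/6$, and \eqref{H} is not assumed.

\subsection{An instability criterion}
\begin{prop}\label{PI}
Suppose that, along a sequence $r\to0$, there are dyadic $L_r\to0$ and $c>0$ with
\[
[V_r]_{L_r}\le\eta,\qquad\inf\operatorname{spec}(P-V_r)\le-cL_r^{-2}.
\]
Then the solutions $u_r$ started from $\phi=1$ are not tight in $C([0,T],\cC)$, for any $T>0$.
\end{prop}

\begin{proof}
Let $T\le1$ and $h=L_r^2$, and suppose tightness. Then $\sup_{t\le T}\|u_r(t)\|_h\le1$ with probability tending to $1$. The constants in \eqref{hstar} do not depend on $L$. So, with probability tending to $1$, \eqref{Nb} holds on all the intervals $I_k=[kh,(k+1)h]\subset[0,T]$.

Let $\Phi\ge0$ be a ground state of $P-V_r$ with $\int\Phi=1$. Then $G_h\Phi=\Lambda\Phi$ with $\Lambda\ge e^c$. Pair \eqref{step} with $\Phi$. For $n=\lfloor T/h\rfloor$ we get
\[
\Lambda^{-n}\langle u_r(nh),\Phi\rangle=1+\sum_{k<n}\Lambda^{-k-1}\langle Z_{I_k},\Phi\rangle+O(h^{\alpha_1-2\kappa}).
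\]
The sum is a centered Gaussian variable. So the right side exceeds $\frac12$ with probability at least $\frac12-o(1)$. On the other hand
\[
|\langle u_r(nh),\Phi\rangle|\le\Lambda^{-1}\|G_hu_r(nh)\|_\infty\le2h^{-\sigma/2},
\]
so the left side tends to $0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
(a) If $f\in H^{1/2}(\T)$, integrating out the transverse variables gives \eqref{H} with $\delta=1$. So Theorem \ref{T1} applies.

For any bounded $f$, the volume of $g_f$ is Lebesgue measure and $\Delta=\partial_1^2+e^{-2f}\partial_2^2+e^{2f}\partial_3^2$. Lift the metric to $\R^3$. Let $\mathsf b$ be the bridge of $\partial_1^2$ from $x_1$ to $x_1$ in time $\lambda^2$, reparametrized by $[0,1]$. The Fourier transform in $x_2,x_3$ and the Feynman--Kac formula give
\[
E_\lambda=(4\pi)^{-3/2}\,\E[\Pi^{-1/2}-1],\qquad
\Pi=\int_0^1e^{2f(\mathsf b)}\int_0^1e^{-2f(\mathsf b)}=\iint\cosh\big(2f(\mathsf b_s)-2f(\mathsf b_{s'})\big)ds\,ds' .
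\]
For $s\in[\frac15,\frac25]$ and $s'\in[\frac35,\frac45]$, the density of $(\mathsf b_s,\mathsf b_{s'})$ is $\gtrsim\lambda^{-2}$ on $[x_1-\lambda,x_1+\lambda]^2$. Since $f$ is bounded, it follows that
\begin{equation}\label{sign}
-E_\lambda\gtrsim o_\lambda^2 .
\end{equation}
Let $W_r=-6\int_{\sqrt{2r}}^1E_\lambda\lambda^{-2}d\lambda\ge0$, a function of $x_1$. By \eqref{sign}, $A_r\lesssim1+W_r$. So \eqref{tad} and Lemma \ref{LB} give
\[
\tfrac12W_r-C\le V_r\le2W_r+C .
\]
By \eqref{sign} and Fubini's theorem,
\[
\lim_{r\to0}\int_\T W_r\gtrsim\iint_{|y-y'|<1/4}\frac{|f(y)-f(y')|^2}{|y-y'|^2}\,dy\,dy' .
\]

Assume $f\notin H^{1/2}$, so that this limit is infinite. Put $\mathsf M_r(\ell)=\ell\sup_a\int_a^{a+\ell}(1+W_r)$. It satisfies $\mathsf M_r(2\ell)\le4\mathsf M_r(\ell)$. It tends to $0$ with $\ell$ for fixed $r$, and to infinity as $r\to0$ for fixed $\ell$. Given $\eta'>0$, we can therefore choose a dyadic $L=L_r\to0$ with $\eta'/4<\mathsf M_r(L)\le\eta'$.

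For $\ell\le R\le L$, the function $m_\ell[V_r]$ is $O(\eta'\ell/L)$, and its mean over a ball of radius $R$ is $O(\eta'\ell^2/(RL))$. Thus
\[
\|m_\ell[V_r]\|_{(R)}\lesssim\eta'(\ell/L)(\ell/R)^{2/3}\le\eta'(\ell/L)^{2/3}\,\ell/R ,
\]
and $[V_r]_L\le\eta$ if $\eta'$ is small.

Let $\chi(x_1)$ equal $1$ on an interval realizing $\mathsf M_r(L)$, and decrease linearly to $0$ over a distance $32L/\eta'$ on each side. Per unit of transverse area,
\[
\langle\chi,(P-V_r)\chi\rangle\le\frac{\eta'}{16L}-\frac{\eta'}{8L}+O(L),\qquad\|\chi\|_{L^2}^2=O(L).
\]
So Proposition \ref{PI} applies.

\smallskip
(b) For large $j$ take disjoint balls $B_j=B(y_j,R_j)$ with $R_j=2^{-j}$. Let $\chi_j$ be cut-offs in $B_j$, equal to $1$ on $\frac12B_j$, with gradient $O(R_j^{-1})$. Let $n_j=\Lambda R_j^{-2}$ with $\Lambda$ a large integer, and put
\[
f=\sum_jf_j,\qquad f_j(x)=\chi_j(x)\cos(n_jx_1).
\]
Each $f_j$ is bounded by $1$ and has Lipschitz constant $O(n_j)$, so $\int|f_j(x)-f_j(y)|^2|x-y|^{-4}dy\lesssim n_j$. Moreover $|f(x)-f(y)|^2\le2\sum_j|f_j(x)-f_j(y)|^2$, and the $j$-th term vanishes unless $x$ or $y$ lies in $B_j$. The energy of $g_f$ in a ball of radius $R$ is therefore $\lesssim\sum_jn_j(R\wedge R_j)^3\lesssim R$. By interpolation $\|f_j\|_{H^{s,p}}\lesssim n_j^sR_j^{3/p}$, and likewise for $e^{\pm2f_j}-1$. This is summable if $sp<3/2$.

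Take $r=n_j^{-2}$. The Gaussian upper bound gives $\|V_r\|_\infty\lesssim n_j$ and $|\fb_r-b_r|\lesssim\log n_j$. Since $[V]_L\lesssim L^2\|V\|_\infty$, we have $[V_r]_L\le\eta$ for some dyadic $L\asymp n_j^{-1/2}$.

On $\frac14B_j$, locality shows that $\fa_r$ differs by $O(R_j^{-1})$ from the function $\fa_r$ of the metric $g_{\cos(n_jx_1)}$. For that metric $o_\lambda\gtrsim1$ when $\sqrt2\le n_j\lambda\le2$. By \eqref{tad} and \eqref{sign}, $V_r\ge cn_j$ on $\frac14B_j$ for large $j$, with $c$ independent of $\Lambda$. A test function supported in that ball gives
\[
\inf\operatorname{spec}(P-V_r)\le CR_j^{-2}-cn_j\le-cn_j/2
\]
if $\Lambda$ is large. So Proposition \ref{PI} applies again. \qed

\subsection{Proof of Corollary \ref{C4}}
(a) If the integral is finite, then \eqref{H} holds with $\delta=2$. If it is infinite, then $\omega(\ell)/\ell\to\infty$, and we use Oskolkov's discretization of a modulus \cite{Os}. Let $n_0=1$ and write $\omega_k=\omega(1/n_k)$. Let $n_{k+1}$ be the least power of $2$ such that
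\[
\omega_{k+1}\le\omega_k/2\qquad\text{and}\qquad n_{k+1}\omega_{k+1}\ge2n_k\omega_k .
\]
Put $f=\sum_k\omega_k\cos(n_kx_1)$. For $1/n_{k+1}\le\ell\le1/n_k$, the increments of $f$ at distance $\ell$ are $\lesssim n_k\omega_k\ell+\omega_{k+1}\lesssim\omega(\ell)$. One of the two conditions fails at $n_{k+1}/2$. By concavity, this gives $\omega(\ell)\le4(n_k\omega_k\ell+\omega_{k+1})$ in the same range. Hence
\[
\sum_kn_k\omega_k^2\gtrsim\int_0^1\omega(\ell)^2\ell^{-2}d\ell=\infty .
\]
So $f\notin H^{1/2}$, and Theorem \ref{T3}(a) applies.

(b) Let $s\ge1/2$ and $\bar p=2sp>3$. The Gagliardo--Nirenberg inequality \cite{BM} gives $H^{s,p}\cap L^\infty\subset H^{1/2,\bar p}$. By Stein's theorem \cite{St}, if $g\in H^{1/2,\bar p}$ with $\bar p>3/2$, then the function $x\mapsto\int|g(x)-g(y)|^2|x-y|^{-4}dy$ is in $L^{\bar p/2}$. H\"older's inequality then gives \eqref{H} with $\delta=2-6/\bar p>0$. For $s<1/2$ use the $C^{1/2}$ counterexample from (a). For $sp<3/2$ use Theorem \ref{T3}(b). \qed

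\end{document}
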